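\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{teo}{Theorem}[section]
\newtheorem{prop}[teo]{Proposition}
\newtheorem{lm}[teo]{Lemma}
\newtheorem{coro}[teo]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[teo]{Remark}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\der}{\partial}
\newcommand{\ep}{\varepsilon}
\newcommand{\om}{\Omega}
\DeclareMathOperator{\dive}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\inte}{int}
\DeclareMathOperator{\Lip}{Lip}

\numberwithin{equation}{section}

\begin{document}

\title[Nonuniqueness at all frequencies]{Nonuniqueness for isotropic acoustic media from boundary measurements at all frequencies}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{Gel'fand problem, Calder\'on problem, wave equation, nonuniqueness, inverse problems}
\subjclass[2020]{35R30, 35J25, 35L05}

\begin{abstract}
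In every dimension $n\geq 3$ we construct two different isotropic media, with measurable coefficients bounded above and away from zero, whose Dirichlet-to-Neumann maps agree at every frequency. They also have the same boundary spectral data and the same response to waves for all time.
\end{abstract}

\maketitle

\section{Introduction}
This paper shows that a bounded isotropic medium in dimension $n\geq3$ is not determined by boundary measurements, even when these are made at all frequencies. The model is the boundary value problem
\begin{equation}\label{helm}
\left\{\begin{array}{rcl}
\dive(\gamma\nabla u)+\lambda m u&=&0\ \mbox{ in }\om\subset\RR^n,\\
u&=&f\ \mbox{ on }\der\om,
\end{array}\right.
\end{equation}
where $\gamma$ and $m$ are measurable functions lying between two positive constants. In acoustics $1/\gamma$ is the density, $m$ is the compressibility and $\lambda$ is the square of the frequency. For $\lambda=0$, \eqref{helm} is the conductivity problem. The task is to recover $(\gamma,m)$ from the Dirichlet-to-Neumann maps
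\[
\Lambda_{\gamma,m}(\lambda):f\mapsto\gamma\frac{\der u}{\der\nu}
\]
for all $\lambda$, or from the corresponding map for the wave equation $m\der_t^2u=\dive(\gamma\nabla u)$. This problem goes back to Gel'fand \cite{Ge}.

Rough coefficients are the rule in geophysical exploration. With this application in mind, Beretta and Francini \cite{BF} proved Lipschitz stability for polygonal conductivity inclusions and asked about three-dimensional inhomogeneous media; for polyhedra see \cite{ABFV,BdHFV}. Their proof starts from the planar theory of rough conductivities \cite{AP,CFR}, in which uniqueness needs no regularity at all. It has recently been found that this fails in space. A preprint of OpenAI \cite{OA} gives two bounded scalar conductivities in $\RR^3$ with the same static Dirichlet-to-Neumann map. Chen, Jiang, Liu and Tao \cite{CJLT} obtain such pairs for all $n\geq3$, with some fractional Sobolev regularity. Both results concern $\lambda=0$ only.

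Seismic experiments provide much more than static data, and it is natural to hope that the extra information restores uniqueness. For sufficiently smooth media two frequencies are enough \cite{Na}. The boundary control method \cite{Be,BK,KKL} solves the time-dependent problem even for smooth anisotropic media, up to the natural gauge, and it extends to limited and piecewise regularity \cite{AKKLT,KK}. It relies, however, on unique continuation \cite{Ta}, which is not available for measurable coefficients. In the negative direction, there are anisotropic counterexamples at one fixed frequency \cite{DHKN}, and there are cloaks at all frequencies whose coefficients degenerate \cite{GKLU}. To our knowledge, uniqueness from all frequencies was open for bounded, uniformly positive, isotropic coefficients. We prove that it fails.

The main new ingredient is a medium containing several disjoint open sets with a common fractal boundary, on which all of them induce the same current distribution. Suitable averages of a wave then obey the equations of a branching one-dimensional network exactly, at every frequency. Two branches of this network can be interchanged without any effect outside.

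Several ideas come from earlier work. Averaging over nested cells that shrink to a Cantor set, and multiplying the coefficient by the square of a potential with sources on that set, are taken from \cite{OA}; see also \cite{DKN}. That paper also uses the Baire method \cite{Ki,DS} to pass to scalar coefficients, and we prove a variant with a lower bound on the gradient. The open sets are a quantitative form of the lakes of Wada \cite{Yo}. Coefficients adapted to the distance from a fractal appear in \cite{DM}. The interchange of branches is a transplantation in the spirit of \cite{Bu}, related to the decomposition of operators on radial trees \cite{NS}.

Section 2 contains the assumptions and the main theorem, which is proved in Section 3. Section 4 discusses the scope of the result and some open questions.

\section{Assumptions and main result}
Let $\om\subset\RR^n$, $n\geq3$, be a bounded connected open set with Lipschitz boundary. A \emph{medium} is a pair $(\gamma,m)$ of measurable functions on $\om$ that lie between two positive constants. With it we associate the bilinear forms
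\[
a(u,\psi)=\int_\om\gamma\nabla u\cdot\nabla\psi,\qquad b(u,\psi)=\int_\om m\,u\psi,\qquad u,\psi\in H^1(\om).
\]
We consider three kinds of boundary data. In each case $\psi\in H^1(\om)$ is arbitrary.

If $\lambda\in\mathbb{C}$ is not a Dirichlet eigenvalue and $u$ solves \eqref{helm} with $f\in H^{1/2}(\der\om)$, the \emph{Dirichlet-to-Neumann map} is given by
\[
\langle\Lambda_{\gamma,m}(\lambda)f,\psi|_{\der\om}\rangle=a(u,\psi)-\lambda b(u,\psi).
\]

If $f\in C_c^\infty((0,\infty);H^{1/2}(\der\om))$, let $u$ be the solution of $m\der_t^2u=\dive(\gamma\nabla u)$ with trace $f$ and zero initial data. The \emph{hyperbolic Dirichlet-to-Neumann map} is given by
\[
\langle(\Lambda^{h}_{\gamma,m}f)(t),\psi|_{\der\om}\rangle=a(u(t),\psi)+b(\der_t^2u(t),\psi).
\]

The \emph{boundary spectral data} are the Dirichlet eigenvalues $\lambda_k$, counted with multiplicity, together with the fluxes $\psi|_{\der\om}\mapsto a(e_k,\psi)-\lambda_kb(e_k,\psi)$ of a $b$-orthonormal basis of eigenfunctions $e_k$.

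Constants denoted by $C$ depend only on $n$, unless stated otherwise.

\begin{teo}\label{mainteo}
Let $Q\subset\om$ be a closed cube. There exist a medium $(\gamma,m)$, with $C^{-1}\leq\gamma,m\leq C$ and $\gamma=m=1$ outside $Q$, and nonnegative Lipschitz functions $\varphi_1,\varphi_2$, vanishing outside $Q$, with $\varphi_1\varphi_2=0$ and $\varphi_1,\varphi_2\not\equiv0$, such that for every $\ep>0$ the two media
\[
(\gamma_i,m_i)=(1+\ep\varphi_i)^2\,(\gamma,m),\qquad i=1,2,
\]
have the following properties.
\begin{enumerate}
\item[(a)] They have the same Dirichlet eigenvalues, and $\Lambda_{\gamma_1,m_1}(\lambda)=\Lambda_{\gamma_2,m_2}(\lambda)$ for every other $\lambda\in\mathbb{C}$.
\item[(b)] $\Lambda^h_{\gamma_1,m_1}=\Lambda^h_{\gamma_2,m_2}$ on the whole time interval $(0,\infty)$.
\item[(c)] Their boundary spectral data coincide, for a suitable choice of the bases.
\item[(d)] There is a linear isomorphism $\mathcal{T}$ of $H^1(\om)$ such that $\mathcal{T}u=u$ outside $Q$ and
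\[
a_2(\mathcal{T}u,\mathcal{T}\psi)=a_1(u,\psi),\qquad b_2(\mathcal{T}u,\mathcal{T}\psi)=b_1(u,\psi)
\]
for all $u,\psi\in H^1(\om)$, where $a_i,b_i$ are the forms of $(\gamma_i,m_i)$.
\end{enumerate}
\end{teo}

\begin{rem}
The two media are not related by a change of variables. Suppose that a bi-Lipschitz map of $\overline\om$ onto itself fixes $\der\om$ and pushes $\gamma_1$ forward to $\gamma_2$. Both coefficients are scalar, so the differential of the map is conformal almost everywhere. By Liouville's theorem \cite{IM} it is a M\"obius map. Since it fixes $\der\om$ pointwise and preserves $\om$, it is the identity, which contradicts $\gamma_1\neq\gamma_2$.

Observe also that the two media have the same sound speed $\sqrt{\gamma/m}$, and that $\gamma_2/\gamma_1\to1$ in the Lipschitz norm as $\ep\to0$.
\end{rem}

\section{Proof of the main result}
Statements (a)--(c) will follow from (d), which is invariant under rigid motions and dilations. We are therefore free to choose $Q$. Put $N=2^n$ and fix an integer $q$ so large that $r=q/(2q+3)$ satisfies
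\begin{equation}\label{ratio}
Nr^{n-1}\geq1 .
\end{equation}
For $n=3$ one can take $q=4$. Note that $Nr^n<1$. Let $Q=Q_0=[0,2q+3]^n$, and let $Q_1,\dots,Q_N$ be the products of $n$ intervals each equal to $[1,q+1]$ or $[q+2,2q+2]$. Denote by $S_j$ the homothety of ratio $r$ that maps $Q$ onto $Q_j$, and set
\[
B=\inte Q\setminus(Q_1\cup\dots\cup Q_N).
\]
Most of the work goes into the following building block.

\begin{prop}\label{block}
There exist open sets $U_0,\dots,U_N$, a compact null set $Z$, a probability measure $\mu$ on $Z$, a number $\ell>0$, a Borel function $w:[0,\ell]\to[1,\infty)$, a Lipschitz function $g:\RR^n\to[0,\ell]$ and a measurable function $\gamma$ on $B$ such that:
\begin{enumerate}
\item[(i)] $B$ is the disjoint union of $U_0,\dots,U_N$ and $Z$, and for $j\geq1$ the set $U_j\cup Q_j$ is open with boundary contained in $Z$;
\item[(ii)] $g=0$ outside $B$, $g=\ell$ on $Z$, and $\gamma$ and $|\nabla g|$ lie in $[C^{-1},C]$ almost everywhere in $B$;
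\item[(iii)] for $j=0,\dots,N$ and every Lipschitz function $\psi$,
\begin{equation}\label{blockflux}
\int_{U_j}\frac{\gamma\nabla g\cdot\nabla\psi}{w(g)}=\int\psi\,d\mu-\frac{1}{|\der Q_j|}\int_{\der Q_j}\psi .
\end{equation}
\end{enumerate}
\end{prop}

Thus each $U_j$ carries a unit current from $\der Q_j$ to $Z$. The essential point is that neither $\mu$ nor $w$ depends on $j$.

We construct the sets in Section \ref{ssets} and the measure in Section \ref{smeasure}. The current is defined in Section \ref{scurrent} and made parallel to $\nabla g$ in Section \ref{sscalar}. In Section \ref{smedium} we nest copies of the block to obtain the medium. Sections \ref{sswap} and \ref{send} construct $\mathcal{T}$.

\subsection{Open sets with a common boundary}\label{ssets}
Let $M$ be a multiple of $32$, to be taken large depending on $n$. In this section and the next, constants implied by $O(\cdot)$ are independent of $M$ and of the level $k$.

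Put $h_k=M^{-k}$. A \emph{$k$-cube} is a closed cube of the grid $h_k\ZZ^n$, and a \emph{$k$-facet} is one of its faces of dimension $n-1$. A union $A$ of $k$-cubes is \emph{monotone} if near each grid vertex, after reversing some axes, a point of $A$ stays in $A$ when any of its coordinates is decreased. The boundary of such a set is locally a Lipschitz graph.

We define closed sets $A_0^k,\dots,A_N^k$, starting from
\[
A_0^0=\RR^n\setminus\inte Q,\qquad A_j^0=Q_j\quad(j\geq1).
\]
We call $j$ the \emph{colour}. A $k$-cube contained in none of the $A_j^k$ is \emph{active}. For an active $k$-cube $P$, let $d_j(P)$ be the least length of a chain of active $k$-cubes that starts at $P$, passes from one cube to the next through a facet, and ends at a cube sharing a facet with $A_j^k$.

\begin{lm}\label{lsets}
For $M$ large the sets can be chosen so that, for every $k\geq0$:
\begin{enumerate}
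\item[(a)] the $A_j^k$ are pairwise disjoint monotone unions of $k$-cubes, and $A_j^k\subset\inte A_j^{k+1}$;
\item[(b)] each active $k$-cube contains exactly $D=M^n-(2n+1)M^{n-1}$ active $(k+1)$-cubes;
\item[(c)] $d_j(P)=O(M)$ for every active $k$-cube $P$ and every $j$.
\end{enumerate}
\end{lm}

\begin{proof}
The initial sets are disjoint and monotone, and they satisfy (c). Suppose level $k$ has been constructed. Give each active $k$-cube $P$ an \emph{arrow} of colour $j$. It points through a facet of $P$ into $A_j^k$ if $d_j(P)=1$, and otherwise to an active cube on which $d_j$ is smaller. The arrows of each colour form a forest.

Label the $(k+1)$-cubes inside each $k$-cube by indices in $\{0,\dots,M-1\}^n$. Those with at least $n-1$ indices divisible by $4$ form a thickened cubic graph, which we call the \emph{lattice}. Two edges of the lattice touch only if they share a vertex. The \emph{node} of colour $j$ in $P$ is the $(k+1)$-cube all of whose indices equal $c_j=4(j+1)$. We obtain $A_j^{k+1}$ from $A_j^k$ by three additions.

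\smallskip
\emph{The layer.} Add all $(k+1)$-cubes that touch $A_j^k$.

\smallskip
\emph{The rods.} For each active $P$, add the straight row of $(k+1)$-cubes that starts at its node of colour $j$ and follows its arrow of colour $j$, up to the next node of that colour or up to the layer.

\smallskip
\emph{The snakes.} This step concerns colour $N$ only, and its purpose is to ensure (b). In each active $P$ consider a self-avoiding lattice path that starts at the node of colour $N$, raises the indices by $4$ one at a time, and then visits all lattice vertices with indices in $[c_N+4,M/8]$. Add the cubes of this path in order, skipping any that belong to a rod, until exactly $(2n+1)M^{n-1}$ of the $(k+1)$-cubes in $P$ are coloured.

\smallskip
The last step is possible for large $M$. Indeed, the layers use at most $2nM^{n-1}$ cubes of $P$, the rods use at most $n(N+1)M$, and the path has at least $(M/32-N-2)^n$ cubes. This proves (b).

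Layers of different colours are at distance at least $h_k-2h_{k+1}$. Every cube of a rod or snake has at least $n-1$ indices in $[4,M/8]$. It therefore touches a layer only where a rod ends on the layer of its own colour. Since $n\geq3$, two rods of colours $i\neq j$ have a common transversal coordinate, in which their indices are $c_i$ and $c_j$. Hence they do not touch. After its first edge, which lies on an axis through the node of colour $N$, a snake meets only lattice vertices with at least two indices larger than $c_N$. No rod passes through such a vertex.

Consequently the new sets are disjoint. Moreover, the rods and snakes of one colour form disjoint \emph{trees} of cubes, each attached to a flat part of the layer along a single facet. The union of $A_j^k$ and its layer is locally a translate of $A_j^k$, so it is monotone. At any other boundary vertex the new set is one of the following: a cube together with some of its neighbours across facets through that vertex, or a half-space with one cube on top. These configurations are monotone, and (a) follows.

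For (c), consider an active $(k+1)$-cube in $P$. It can leave the lattice in at most two steps through active cubes, because an active lattice vertex has at most one neighbour in a tree, namely the end of a snake. Once off the lattice, it has two indices not divisible by $4$. It can then move to a nearby cube whose indices are all congruent to $2$ modulo $4$, without meeting the lattice or a layer. Cubes of this last kind are joined inside $P$ by straight rows that also avoid the lattice and the layers. Thus any two active $(k+1)$-cubes in $P$ are joined by a chain of length $O(M)$. As $P$ contains part of a rod of each colour, (c) holds at level $k+1$.
\end{proof}

Define
\[
U_j=\Big(\bigcup_{k\geq0}A_j^k\Big)\setminus A_j^0,\qquad Z=\bigcap_{k\geq0}\ \bigcup\{P:\ P\mbox{ is an active $k$-cube}\}.
\]
By Lemma \ref{lsets}(a) these sets satisfy Proposition \ref{block}(i). Since $D<M^n$, the set $Z$ has measure zero.

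From now until the end of Section \ref{scurrent} we fix a colour and write $A^k=A_j^k$. We call $\mathcal{O}_k=\inte A^{k+1}\setminus A^k$ the $k$-th \emph{shell}.

\begin{lm}\label{lshell}
There are homeomorphisms $\Psi_k:\der A^k\times[0,1]\to\overline{\mathcal{O}_k}$, with $\Psi_k(x,0)=x$ and $\Psi_k(\der A^k\times\{1\})=\der A^{k+1}$, that have the following properties.
\begin{enumerate}
\item[(a)] After translation and dilation of space by $1/h_k$, the restrictions of $\Psi_k$ to the sets $s\times[0,1]$, with $s$ a $k$-facet of $\der A^k$, belong to a finite family of piecewise polynomial bi-Lipschitz maps. This family does not depend on $k$.
\item[(b)] $\Psi_k(x,1)=x+O(h_{k+1})$, except on a set of diameter $O(h_{k+1})$ under each tree. This set is mapped onto the exposed surface of the tree and a neighbourhood of its base.
\end{enumerate}
\end{lm}

\begin{proof}
Rescale so that $h_k=1$, and put $A=A^k$ and $A_\delta=A+[-\delta,\delta]^n$. For a grid vertex $p$, set $v_i(p)=\pm1$ if a facet of $\der A$ through $p$ has outer normal $\pm e_i$, and $v_i(p)=0$ if there is no such facet. By monotonicity both signs cannot occur. Let $\theta$ be the even piecewise linear function that equals $1$ on $[0,1/4]$, equals $0$ on $[3/4,\infty)$ and is affine in between. Define
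\[
v(x)=\sum_{p\in\ZZ^n}v(p)\prod_{i=1}^n\theta(x_i-p_i),\qquad H_\delta(x)=x+\delta v(x).
\]
For $M$ large and $0\leq\delta\leq1/M$, the map $H_\delta$ is a bi-Lipschitz homeomorphism of $\RR^n$.

We claim that $H_\delta(A)=A_\delta$. Given $x$, let $I$ be the set of $i$ for which $x_i$ is within $1/4$ of an integer. In the open cube of half-side $1/4$ centred at $x$, the set $A$ is a monotone union of orthants in the variables indexed by $I$. Suppose this union depends on the $i$-th variable. Then every vertex contributing to $v(x)$ lies on a facet of $\der A$ normal to $e_i$, and $v_i(x)$ is the sign of its outer normal. Adding $[-\delta,\delta]^n$ to a monotone union of orthants translates it by $\delta$ times these signs. Hence $x\in A$ if and only if $H_\delta(x)\in A_\delta$.

It follows that $(x,z)\mapsto H_{z/M}(x)$ maps $\der A\times[0,1]$ bijectively onto the layer. Its inverse is Lipschitz, because $z/M$ is the $\ell^\infty$ distance of the image point from $A$.

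Each tree is built by gluing cubes one at a time, and each new cube meets the previous set in exactly one facet. Such a gluing changes a piecewise linear manifold by a piecewise linear homeomorphism that is the identity outside an arbitrarily small neighbourhood of that facet \cite[Lemma 3.25]{RS}. We compose the map above with these homeomorphisms, making one choice for each shape of tree. By Lemma \ref{lsets}(c) there are only finitely many shapes.
\end{proof}

\subsection{A common boundary measure}\label{smeasure}
For each $(k+1)$-facet $s'$ of $\der A^{k+1}$, choose as its \emph{parent} a $k$-facet $s$ of $\der A^k$ such that $\Psi_k(s\times\{1\})$ meets $s'$. By Lemma \ref{lshell}(b), the preimage of $s'$ under $\Psi_k(\cdot,1)$ lies in the facets that touch $s$.

If $s'$ lies on a tree, its parent is the facet at which the arrows of that tree end. Otherwise its parent is at distance $O(h_k)$. In both cases Lemma \ref{lsets}(c) gives
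\begin{equation}\label{jump}
|x-x'|=O(h_{k-1})\qquad\mbox{for }x\in s,\ x'\in s'.
\end{equation}

By Lemma \ref{lsets}(b), the uniform probability measures on the centres of the active $k$-cubes converge weakly. Their limit $\mu$ is supported in $Z$ and does not depend on the colour.

\begin{lm}\label{lflux}
For $M$ large there are numbers $F(s)$, attached to the $k$-facets $s$ of $\der A^k$ for all $k\geq1$, with the following properties. Each $F(s)$ is the sum of $F(s')$ over the children $s'$ of $s$. The numbers at each level add up to $1$. Moreover
\begin{equation}\label{Fbounds}
C^{-1}D^{-k}\leq F(s)\leq CD^{-k},
\end{equation}
and, for every continuous function $\psi$,
\begin{equation}\label{Flimit}
\lim_{k\to\infty}\sum_{s\subset\der A^k}\frac{F(s)}{|s|}\int_s\psi=\int\psi\,d\mu .
\end{equation}
\end{lm}

\begin{proof}
For an active $k'$-cube $P$, let $\sigma(P)$ be the facet of $\der A^{k'}$ at which the arrows starting from $P$ end. By Lemma \ref{lsets}(c) and \eqref{jump},
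\begin{equation}\label{ancestor}
\mbox{the ancestor of $\sigma(P)$ at level $k\leq k'$ lies within $O(h_{k-1})$ of $P$.}
\end{equation}
For a $k$-facet $s$, let $F_{k'}(s)$ be the proportion of active $k'$-cubes $P$ for which $\sigma(P)$ descends from $s$. Along a subsequence of $k'\to\infty$, these numbers converge for all $s$. Call the limits $F(s)$. Additivity and normalization are clear. The limit \eqref{Flimit} and the upper bound in \eqref{Fbounds} follow from \eqref{ancestor} and Lemma \ref{lsets}(b).

For the lower bound, let $y$ be the point of the outer surface of the layer that lies above the centre of $s$. Every cube of a tree has an index at most $M/8$ in some direction tangent to $s$. Therefore, within distance $Mh_{k+1}/4$ of $y$, the set $A^{k+1}$ is a half-space and all the other $(k+1)$-cubes are active.

Let $P_s$ be an active $(k+1)$-cube containing $y$, and let $P\subset P_s$ be an active $k'$-cube with $k'\geq k+2$. By \eqref{ancestor}, the ancestor $s''$ of $\sigma(P)$ at level $k+2$ lies within $O(h_{k+1})$ of $y$. We claim that the parent $s'$ of $s''$ does too. This is clear unless $s''$ lies on a tree. In that case $s''$ is a facet of a tree cube inside an active $(k+1)$-cube $P'$ at distance $O(h_{k+1})$ from $y$. A straight chain from $P'$ to the half-space shows that $d_j(P')=O(1)$, so the arrows from $P'$ end within $O(h_{k+1})$ of $y$. This proves the claim.

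For $M$ large, Lemma \ref{lshell}(b) now shows that the parent of $s'$ is $s$. Thus all active $k'$-cubes in $P_s$ count towards $F_{k'}(s)$. Their proportion is at least $C^{-1}D^{-k}$.
\end{proof}

We now fix $M$, depending only on $n$, so that the preceding lemmas hold and $D\geq M^{n-1}$.

\subsection{The current in a shell}\label{scurrent}
Set
\[
w_k=D^kh_k^{n-1}\geq1,\qquad \ell_k=\sum_{i<k}h_i,\qquad \ell=\sum_{i\geq0}h_i .
\]
Define a probability density $p_k$ on $\der A^k$ as follows. For $k\geq1$ it equals $F(s)/|s|$ on the facet $s$. For $k=0$ it is constant. By \eqref{Fbounds},
\begin{equation}\label{pk}
C^{-1}\leq w_kp_k\leq C.
\end{equation}

\begin{lm}\label{lcurrent}
There are a Lipschitz function $g^k$ on $\RR^n$, equal to $\ell_k$ on $A^k$ and to $\ell_{k+1}$ outside $A^{k+1}$, and a vector field $X$ on $\mathcal{O}_k$, such that $\nabla g^k$ and $X$ are continuous on an open subset of $\mathcal{O}_k$ of full measure,
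\begin{equation}\label{cone}
|\nabla g^k|\leq C,\qquad|X|\leq C,\qquad X\cdot\nabla g^k\geq C^{-1}\qquad\mbox{a.e. in }\mathcal{O}_k,
\end{equation}
and, for every Lipschitz function $\psi$,
\begin{equation}\label{shellflux}
\frac1{w_k}\int_{\mathcal{O}_k}X\cdot\nabla\psi=\int_{\der A^{k+1}}\psi\,p_{k+1}-\int_{\der A^k}\psi\,p_k .
\end{equation}
\end{lm}

\begin{proof}
Let $\tilde p$ be the density on $\der A^k$ obtained by pulling back the measure with density $p_{k+1}$ under $\Psi_k(\cdot,1)$. By Lemma \ref{lshell}(a), it also satisfies \eqref{pk}, and it is continuous off a closed null set. We first find a tangential field $T$ on $\der A^k$, continuous in each open facet, such that
\begin{equation}\label{tang}
|T|\leq Ch_k/w_k,\qquad\int_{\der A^k}T\cdot\nabla\psi=\int_{\der A^k}(\tilde p-p_k)\psi
\end{equation}
for all Lipschitz functions $\psi$ on $\der A^k$.

For $k\geq1$, write $p_k-\tilde p$ as a sum over the facets $s$. The term for $s$ is the density on $s$ minus the pulled-back densities of its children. This term has mean zero by Lemma \ref{lflux}, and it is supported in the facets that touch $s$. Since $\der A^k$ is locally a Lipschitz graph, these facets are connected through common faces of dimension $n-2$. For $k=0$, use a single term on the connected surface $\der Q_j$.

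For each term, fields that are linear on two adjacent facets transfer mass between them. In this way we reduce to functions with mean zero on each facet. On a single facet we use the gradient of the solution of the Neumann problem, which is bounded and continuous by reflection and $W^{2,p}$ estimates. The supports have bounded overlap, so the sum of all these fields satisfies \eqref{tang}.

On $\der A^k\times[0,1]$ put $p(x,z)=(1-z)p_k(x)+z\tilde p(x)$. By \eqref{tang}, the field $(T,p)$ is divergence free, with normal component $p_k$ at $z=0$ and $\tilde p$ at $z=1$. Define
\[
g^k\circ\Psi_k=\ell_k+h_kz,\qquad X\circ\Psi_k=w_k\,\frac{D\Psi_k\,(T,p)}{|\det D\Psi_k|}.
\]
A change of variables gives \eqref{shellflux}. By Lemma \ref{lshell}(a), $|\det D\Psi_k|$ is comparable to $h_k$, while $|D_x\Psi_k|\leq C$ and $|\der_z\Psi_k|\leq Ch_k$. Finally,
\[
(X\cdot\nabla g^k)\circ\Psi_k=\frac{w_kh_kp}{|\det D\Psi_k|}.
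\]
Together with \eqref{pk} and \eqref{tang}, these facts give \eqref{cone}.
\end{proof}

\subsection{Reduction to a scalar coefficient}\label{sscalar}
The next lemma makes the current parallel to the gradient. Its lower bound on the gradient is what will keep $m$ away from zero.

\begin{lm}\label{lscalar}
Let $\mathcal{O}$ be a bounded open set, $g$ a Lipschitz function and $X$ a vector field on $\mathcal{O}$. Assume that $\nabla g$ and $X$ are continuous on an open subset of full measure, and that there
\[
|\nabla g|\leq L,\qquad|X|\leq L,\qquad X\cdot\nabla g\geq1/L.
\]
Then there are a Lipschitz function $\phi$ and a bounded field $Y$, both vanishing outside $\mathcal{O}$, with $\dive Y=0$ in $\RR^n$, and a measurable function $\gamma$, such that
\[
X+Y=\gamma\nabla(g+\phi),\qquad C_L^{-1}\leq\gamma\leq C_L,\qquad C_L^{-1}\leq|\nabla(g+\phi)|\leq C_L
\]
almost everywhere in $\mathcal{O}$. The constant $C_L$ depends only on $L$.
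\end{lm}

\begin{proof}
Nothing needs to be done where $X$ is parallel to $\nabla g$. We may thus assume that $\nabla g$ and $X$ are continuous and linearly independent throughout $\mathcal{O}$.

\smallskip
\emph{Step 1: an open set of pairs.} Given $R>1$, consider the points
\[
z^\pm=\Big(a\eta+\frac{b}{\gamma^\pm}\,\xi,\ \gamma^\pm a\eta+b\xi\Big)\in\RR^n\times\RR^n,
\]
where $\eta,\xi$ are orthonormal, the numbers $a,b,\gamma^-,\gamma^+$ lie in $(1/R,R)$, and $\gamma^-<\gamma^+$. Let $\mathcal{S}$ be the closure of the set of these points. Each element of $\mathcal{S}$ has the form $(E,\gamma E)$, with $1/R\leq\gamma\leq R$ and $1/R\leq|E|\leq2R^2$.

Let $\mathcal{V}$ be the union of the open segments $(z^-,z^+)$. A point of $\mathcal{V}$ has the form
\begin{equation}\label{laminate}
(E,J)=\Big(a\eta+\frac bH\,\xi,\ Aa\eta+b\xi\Big),
\end{equation}
where, for some $\vartheta\in(0,1)$,
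\[
A=\vartheta\gamma^++(1-\vartheta)\gamma^-,\qquad\frac1H=\frac{\vartheta}{\gamma^+}+\frac{1-\vartheta}{\gamma^-}.
\]
Since $A>H$, the vectors $E$ and $J$ are independent. A nearby pair spans a nearby plane, and so it has the form \eqref{laminate} with nearby $\eta,\xi,a,b,A,H$. For fixed $\vartheta$, the map $(\gamma^+,\gamma^-)\mapsto(A,1/H)$ has nonzero Jacobian. Hence $\mathcal{V}$ is open.

If $R$ is large depending on $L$, then $\mathcal{V}$ contains every value $(E,J)$ of $(\nabla g,X)$. To see this, let $\alpha\in(0,\pi/2)$ be the angle between $E$ and $J$; it is bounded away from $\pi/2$. Choose $\eta,\xi$ in their plane so that $J$ and $E$ lie in the positive quadrant, at angles $\pi/4-\alpha/2$ and $\pi/4+\alpha/2$ from $\eta$. Then \eqref{laminate} holds with $A>H$, and $a,b,A,H$ lie in a compact subset of $(0,\infty)$ that depends only on $L$. Now take $\vartheta=1/2$ and $\gamma^\pm=A\pm\sqrt{A^2-AH}$.

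\smallskip
\emph{Step 2: oscillations.} Let $\mathcal{X}_0$ be the set of pairs $z=(\nabla(g+\phi),X+Y)$ with values in $\mathcal{V}$, where $\phi$ and $Y$ are smooth and compactly supported in $\mathcal{O}$, and $\dive Y=0$. We claim that every $z\in\mathcal{X}_0$ is the weak $L^2$ limit of a sequence $z_\kappa\in\mathcal{X}_0$ such that
\begin{equation}\label{osc}
\liminf_{\kappa\to\infty}\|z_\kappa-z\|_{L^2}^2\geq C^{-1}\int_{\mathcal{O}}\dist(z,\mathcal{S})^2 .
\end{equation}
Let $x_0$ be a point with $z(x_0)\notin\mathcal{S}$. The segment that defines $z(x_0)$ provides a vector $\zeta=(\zeta_1\xi,\zeta_2\eta)$, of length $\frac12\dist(z(x_0),\mathcal{S})$, with $z(x_0)+[-1,1]\zeta\subset\mathcal{V}$. On any sufficiently small ball about $x_0$, the segments $z(x)+[-1,1]\zeta$ stay in a compact subset of $\mathcal{V}$, and $|\zeta|\geq\frac14\dist(z(x),\mathcal{S})$.

Let $0\leq\chi\leq1$ be a cutoff supported in such a ball and equal to $1$ on the concentric ball of half the radius. Put $\sigma=\kappa^{-1}\chi\sin(\kappa\,\xi\cdot x)$. Add $\zeta_1\sigma$ to $\phi$, and add the divergence-free field
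\[
\zeta_2\big((\xi\cdot\nabla\sigma)\eta-(\eta\cdot\nabla\sigma)\xi\big)
\]
to $Y$. This changes $z$ by $\chi\cos(\kappa\,\xi\cdot x)\zeta+O(1/\kappa)$, so the new pair belongs to $\mathcal{X}_0$ for large $\kappa$. By Vitali's theorem, finitely many disjoint balls of this kind carry at least half of the integral in \eqref{osc}. Perturbing in all of them proves the claim.

\smallskip
\emph{Step 3: the Baire argument.} The weak closure $\mathcal{X}$ of $\mathcal{X}_0$ in $L^2$ is a nonempty compact metrizable space. The identity map from $\mathcal{X}$ to $L^2$ with the norm topology is a pointwise limit of continuous maps, namely finite rank projections. By Baire's theorem it has a point of continuity $z$.

Choose $z^i\in\mathcal{X}_0$ converging to $z$ weakly, and hence strongly. Apply \eqref{osc} to each $z^i$ and take a diagonal sequence. It also converges to $z$ weakly, and hence strongly. Therefore $\int\dist(z^i,\mathcal{S})^2\to0$, and $z\in\mathcal{S}$ almost everywhere. The corresponding functions $\phi$ are uniformly Lipschitz and the fields $Y$ are uniformly bounded. Their limits have the required properties.
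\end{proof}

\begin{proof}[Proof of Proposition \ref{block}]
Apply Lemma \ref{lscalar} in every shell of every colour. Denote the modified function in the $k$-th shell of colour $j$ by $g_j^k$. Identity \eqref{shellflux} is unchanged, and now $X=\gamma\nabla g^k_j$, with uniform bounds. Testing it with $(g_j^k-\ell_{k+1})_+$ and $(\ell_k-g_j^k)_+$ gives $\ell_k\leq g_j^k\leq\ell_{k+1}$. These inequalities are strict almost everywhere in the shell, because the gradient does not vanish. Set
\[
g=\ell-\sum_{j=0}^N\sum_{k\geq0}(\ell_{k+1}-g_j^k),\qquad w=w_k\ \mbox{ on }[\ell_k,\ell_{k+1}),\qquad w(\ell)=1.
\]
The series converges uniformly, and the gradients of its terms are carried by disjoint shells. So $g$ is Lipschitz, equals $g_j^k$ in the corresponding shell, and satisfies (ii). Summing \eqref{shellflux} over $k$ and using \eqref{Flimit} gives (iii).
\end{proof}

\subsection{Definition of the medium and averages}\label{smedium}
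For a word $\alpha=j_1\dots j_l$ in the letters $1,\dots,N$, possibly empty, put $|\alpha|=l$ and $S_\alpha=S_{j_1}\circ\dots\circ S_{j_l}$. Let $Q_\alpha$, $Z_\alpha$ and $\mu_\alpha$ be the images of $Q$, $Z$ and $\mu$ under $S_\alpha$. The sets $S_\alpha(B)$ are disjoint, and they cover $Q$ up to a null set because $Nr^n<1$.

The function
\[
\tau_0=g+2(\ell-g)\sum_{j=1}^N\chi_{U_j\cup Q_j}
\]
is Lipschitz by Proposition \ref{block}. It equals $0$ outside $Q$, $\ell$ on $Z$, and $2\ell$ on $Q_1,\dots,Q_N$. Define the \emph{depth}
\[
\tau=\sum_\alpha r^{|\alpha|}\,\tau_0\circ S_\alpha^{-1}.
\]
This function is Lipschitz, and $C^{-1}\leq|\nabla\tau|\leq C$ almost everywhere in $Q$. Extend $\gamma$ to $S_\alpha(B)$ as $\gamma\circ S_\alpha^{-1}$, and set
\begin{equation}\label{defm}
m=\gamma|\nabla\tau|^2\quad\mbox{in }Q,\qquad\gamma=m=1\quad\mbox{outside }Q .
\end{equation}
This is the medium of Theorem \ref{mainteo}.

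Put
\[
t_l=2\ell\sum_{i<l}r^i,\qquad \tau_l^*=t_l+r^l\ell,\qquad I_l=[\tau^*_{l-1},\tau^*_l].
\]
If $|\alpha|=l$, then $\tau=t_l$ on $\der Q_\alpha$ and $\tau=\tau^*_l$ on $Z_\alpha$. For $\alpha=\beta j$ of length $l\geq1$, define the \emph{branch} $G_\alpha$ and the \emph{edge} $E_\alpha$ by
\[
G_\alpha=S_\beta(U_j\cup Q_j),\qquad E_\alpha=S_\beta(U_j)\cup\der Q_\alpha\cup S_\alpha(U_0).
\]
The branch is open, and its boundary lies in $Z_\beta$. It is the disjoint union of $E_\alpha$, $Z_\alpha$ and the branches $G_{\alpha1},\dots,G_{\alpha N}$. On $E_\alpha$ the depth takes its values in $I_l$.

For $\theta\in I_l$ let
\[
W(\theta)=\begin{cases}r^{(l-1)(n-1)}\,w\big((t_l-\theta)/r^{l-1}\big)&\mbox{if }\theta<t_l,\\
r^{l(n-1)}\,w\big((\theta-t_l)/r^{l}\big)&\mbox{if }\theta\geq t_l.\end{cases}
\]
Apply \eqref{blockflux}, rescaled, in $S_\beta(U_j)$ and in $S_\alpha(U_0)$. The two averages over $\der Q_\alpha$ cancel, and we obtain
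\begin{equation}\label{edgeflux}
\int_{E_\alpha}\frac{\gamma\nabla\tau\cdot\nabla\psi}{W(\tau)}=\int\psi\,d\mu_\alpha-\int\psi\,d\mu_\beta
\end{equation}
for every Lipschitz function $\psi$.

The choice \eqref{defm} of $m$ ensures that one and the same averaging operation is compatible with both forms $a$ and $b$. This is why the construction works at all frequencies.

\begin{lm}\label{laverage}
Let $\alpha=\beta j$ have length $l$, and let $v$ be Lipschitz. There is a unique Lipschitz function $v_\alpha$ on $I_l$ such that, for all bounded Borel functions $f$,
\begin{equation}\label{avg}
\int_{E_\alpha}m\,v\,f(\tau)=\int_{I_l}Wv_\alpha f,\qquad
\int_{E_\alpha}f(\tau)\,\gamma\nabla\tau\cdot\nabla v=\int_{I_l}Wv_\alpha'f .
\end{equation}
It satisfies $|v_\alpha'|\leq C\Lip(v)$ and
\begin{equation}\label{ends}
v_\alpha(\tau^*_{l-1})=\int v\,d\mu_\beta,\qquad v_\alpha(\tau^*_l)=\int v\,d\mu_\alpha .
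\end{equation}
Moreover, $\int_{E_\alpha}m\,f(\tau)=\int_{I_l}Wf$.
\end{lm}

\begin{proof}
Let $J=\gamma\nabla\tau/W(\tau)$, so that $J\cdot\nabla\tau=m/W(\tau)$. Take for $\psi$ in \eqref{edgeflux} a Lipschitz function of $\tau$. This shows that $\tau$ pushes the measure $J\cdot\nabla\tau\,dx$ on $E_\alpha$ forward to Lebesgue measure on $I_l$. The last assertion follows, and in particular $W$ is integrable. Define
\[
v_\alpha(\theta)=\int v\,d\mu_\beta+\int_{E_\alpha\cap\{\tau<\theta\}}J\cdot\nabla v .
\]
Since $|J\cdot\nabla v|\leq C\Lip(v)\,J\cdot\nabla\tau$, we have $|v_\alpha'|\leq C\Lip(v)$ and
\[
\int_{E_\alpha}f(\tau)\,J\cdot\nabla v=\int_{I_l}fv_\alpha' .
\]
Identity \eqref{ends} follows from \eqref{edgeflux}.

Now let $\hat f$ be the primitive of $f$ that vanishes at $\tau^*_l$. Taking $\psi=v\hat f(\tau)$ in \eqref{edgeflux} gives
\[
\int_{I_l}\hat fv_\alpha'+\int_{E_\alpha}vf(\tau)\,J\cdot\nabla\tau=-\hat f(\tau^*_{l-1})\,v_\alpha(\tau^*_{l-1}).
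\]
After an integration by parts, this becomes
\[
\int_{E_\alpha}vf(\tau)\,J\cdot\nabla\tau=\int_{I_l}fv_\alpha .
\]
The two identities just obtained extend to integrable $f$. Replacing $f$ by $Wf$ gives \eqref{avg}. The first identity in \eqref{avg} determines $v_\alpha$ uniquely.
\end{proof}

For a Lipschitz function $f$ on $I_l$ and a word $\alpha$ of length $l$, we write
\[
[f]_\alpha=\Big(f\big(\min\{\tau,\tau^*_l\}\big)-f(\tau^*_{l-1})\Big)\ \mbox{ in }G_\alpha,\qquad [f]_\alpha=0\ \mbox{ elsewhere}.
\]
Since $\tau=\tau^*_{l-1}$ on $\der G_\alpha$, this function is Lipschitz on $\RR^n$. It is bounded by $Cr^l\Lip(f)$. Its gradient is $f'(\tau)\nabla\tau$ in $E_\alpha$ and vanishes almost everywhere outside $E_\alpha$. The edges are disjoint, and so are the branches of a given length. Hence any series $\sum_\alpha[f_\alpha]_\alpha$ with $\sup_\alpha\Lip(f_\alpha)<\infty$ converges uniformly to a Lipschitz function.

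\subsection{Interchange of two branches}\label{sswap}
Let $K=\bigcap_l\bigcup_{|\alpha|=l}Q_\alpha$ and $K_i=K\cap Q_i$. Let $\nu_i$ be the probability measure on $K_i$ given by the weak limit
\[
\nu_i=\lim_{l\to\infty}N^{-l}\sum_{|\beta|=l}\mu_{i\beta}.
\]
The translation $\pi=S_2\circ S_1^{-1}$ maps $K_1$ onto $K_2$ and $\nu_1$ to $\nu_2$.

For a Lipschitz function $v$, define
\[
f_\beta=v_{2\beta}-v_{1\beta},\qquad Rv=v+\sum_\beta\big([f_\beta]_{1\beta}-[f_\beta]_{2\beta}\big),
\]
where $\beta$ runs over all words, including the empty one.

\begin{lm}\label{lswap}
The map $R$ is a linear involution of the space of Lipschitz functions. It satisfies $Rv=v$ outside $G_1\cup G_2$, and in particular on $Z$. Moreover $(Rv)\circ\pi=v$ on $K_1$, and
\begin{equation}\label{isometry}
\int_Q\gamma|\nabla Rv|^2=\int_Q\gamma|\nabla v|^2,\qquad\int_Qm(Rv)^2=\int_Qmv^2 .
\end{equation}
\end{lm}

\begin{proof}
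By Lemma \ref{laverage} the functions $f_\beta$ are uniformly Lipschitz, so $Rv$ is Lipschitz. By \eqref{ends}, $f_\emptyset(\tau^*_0)=0$, and $f_\beta$ agrees with each $f_{\beta j}$ at the common endpoint of their intervals. The series therefore telescopes:
\begin{equation}\label{onedges}
Rv=v+f_\beta(\tau)\ \mbox{ in }E_{1\beta},\qquad Rv=v-f_\beta(\tau)\ \mbox{ in }E_{2\beta}.
\end{equation}
It follows that $(Rv)_{1\beta}=v_{2\beta}$ and $(Rv)_{2\beta}=v_{1\beta}$. Hence $R^2v=v$.

Let $x\in K_1$, and let $\beta$ run through the words with $x\in Q_{1\beta}$. As $|\beta|\to\infty$, the measures $\mu_{1\beta}$ and $\mu_{2\beta}$ concentrate at $x$ and $\pi(x)$. By \eqref{ends},
\[
Rv(\pi(x))=v(\pi(x))-\lim_{|\beta|\to\infty}\Big(\int v\,d\mu_{2\beta}-\int v\,d\mu_{1\beta}\Big)=v(x).
\]

Finally, let $l=|\beta|+1$. By \eqref{onedges} and Lemma \ref{laverage},
\[
\int_{E_{1\beta}\cup E_{2\beta}}\gamma\big(|\nabla Rv|^2-|\nabla v|^2\big)
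=2\int_{I_l}Wf_\beta'\,(v_{1\beta}'-v_{2\beta}')+2\int_{I_l}W(f_\beta')^2=0 .
\]
In the same way,
\[
\int_{E_{1\beta}\cup E_{2\beta}}m\big((Rv)^2-v^2\big)
=2\int_{I_l}Wf_\beta\,(v_{1\beta}-v_{2\beta})+2\int_{I_l}Wf_\beta^2=0 .
\]
These edges cover $G_1\cup G_2$ up to a null set, which gives \eqref{isometry}.
\end{proof}

\subsection{Equality of the boundary data}\label{send}
We can now complete the proof of Theorem \ref{mainteo}. Let $\phi_l$ be a primitive of $N^{1-l}/W$ on $I_l$. Since $w\geq1$, condition \eqref{ratio} gives
\[
0<\phi_l'\leq N^{1-l}r^{-l(n-1)}\leq N .
\]
For $i=1,2$ define
\[
\varphi_i=\sum_\beta\,[\phi_{|\beta|+1}]_{i\beta}.
\]
These functions are Lipschitz, nonnegative and not identically zero, and $\varphi_i$ vanishes outside $G_i$. In particular $\varphi_1\varphi_2=0$. On $K_i$, the function $\varphi_i$ equals a constant $\varphi_\infty$ that does not depend on $i$.

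In $E_{i\beta}$ we have $\gamma\nabla\varphi_i=N^{-|\beta|}\gamma\nabla\tau/W(\tau)$. Multiply \eqref{edgeflux} by $N^{-|\beta|}$ and sum over $\beta$. The sum telescopes to
\begin{equation}\label{source}
\int_Q\gamma\nabla\varphi_i\cdot\nabla\psi=\int\psi\,d\nu_i-\int\psi\,d\mu
\end{equation}
for every Lipschitz function $\psi$.

Put $\rho_i=1+\ep\varphi_i$, so that $(\gamma_i,m_i)=\rho_i^2(\gamma,m)$. For a Lipschitz function $v$ we have the pointwise identity
\[
\rho_i^2\,|\nabla(v/\rho_i)|^2=|\nabla v|^2-\nabla\rho_i\cdot\nabla(v^2/\rho_i).
\]
Recall that $\rho_i=1$ on $Z$ and $\rho_i=1+\ep\varphi_\infty$ on $K_i$. Using \eqref{source} with $\psi=v^2/\rho_i$, we obtain
\begin{equation}\label{ground}
\int_Q\gamma_i|\nabla(v/\rho_i)|^2=\int_Q\gamma|\nabla v|^2+\ep\int v^2\,d\mu-\frac{\ep}{1+\ep\varphi_\infty}\int v^2\,d\nu_i .
\end{equation}
By Lemma \ref{lswap}, the right-hand side for $i=1$ and the function $v$ equals the right-hand side for $i=2$ and the function $Rv$. Also $m_i(v/\rho_i)^2=mv^2$. Therefore the operator
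\[
\mathcal{T}u=\rho_2^{-1}R(\rho_1u)
\]
is a bijection of the space of Lipschitz functions that satisfies
\begin{equation}\label{local}
\int_Q\gamma_2|\nabla\mathcal{T}u|^2=\int_Q\gamma_1|\nabla u|^2,\qquad
\int_Qm_2(\mathcal{T}u)^2=\int_Qm_1u^2 .
\end{equation}
Furthermore, $\mathcal{T}u-u$ is supported in $\overline{G_1\cup G_2}\subset\inte Q$ and depends only on $u|_Q$. By density, $\mathcal{T}$ and its inverse extend continuously to $H^1(\om)$. Polarization gives (d).

The operator $\mathcal{T}$ preserves traces on $\der\om$, so it maps $H^1_0(\om)$ onto itself. For all $u,\psi\in H^1(\om)$ and $\lambda\in\mathbb{C}$,
\[
a_2(\mathcal{T}u,\mathcal{T}\psi)-\lambda b_2(\mathcal{T}u,\mathcal{T}\psi)=a_1(u,\psi)-\lambda b_1(u,\psi).
\]
Thus $\mathcal{T}$ maps the solutions of \eqref{helm} for the first medium onto those for the second, preserving their traces and fluxes. It also maps a $b_1$-orthonormal basis of Dirichlet eigenfunctions to a $b_2$-orthonormal one. This proves (a) and (c).

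Since $\mathcal{T}$ does not depend on time, it likewise maps solutions of the first wave equation to solutions of the second, with the same traces and fluxes. This proves (b). \qed

\medskip
Because the construction is local, it can be repeated.

\begin{coro}
For every ball compactly contained in $\om$ there is a family of distinct media, of the cardinality of the continuum, with the following properties. The media obey common positive upper and lower bounds, and they equal $(1,1)$ outside the ball. They all have the same Dirichlet-to-Neumann maps at all frequencies, the same hyperbolic Dirichlet-to-Neumann map and the same boundary spectral data.
\end{coro}

\begin{proof}
Fix $\ep=1$ and choose infinitely many disjoint closed cubes in the ball. In each cube place a dilated copy of either $(\gamma_1,m_1)$ or $(\gamma_2,m_2)$. Given two such media, apply the dilated copy of $\mathcal{T}$ or $\mathcal{T}^{-1}$ in every cube where they differ. By \eqref{local}, the resulting corrections form a convergent series in $H^1_0(\om)$. We obtain an isomorphism of $H^1(\om)$ that preserves traces and both forms, and we conclude as above.
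\end{proof}

\section{Final remarks and extensions}
By \eqref{local}, Theorem \ref{mainteo} remains valid if the two media are extended outside $Q$ by any common coefficients. It also covers Neumann and Robin conditions, the heat equation $m\der_tu=\dive(\gamma\nabla u)$, and experiments with sources and receivers anywhere outside $Q$. The restriction $n\geq3$ is needed, since in a simply connected planar domain the static data already determine $\gamma$ \cite{AP}.

The proof shows why the boundary control method cannot work in this generality. By Lemma \ref{lswap}, $R$ extends to a unitary involution of $L^2(\om,m\,dx)$ that commutes with the Dirichlet realization of $m^{-1}\dive(\gamma\nabla\,\cdot\,)$. Its eigenspace for the eigenvalue $-1$ is infinite dimensional, and it consists of functions vanishing outside $G_1\cup G_2$. Waves that start in this space never leave $Q$.

The coefficients constructed here are merely measurable, and their contrast is a large dimensional constant. The result therefore does not conflict with the stability theorems for polygonal and polyhedral media \cite{BF,ABFV,BdHFV}. It shows that theorems of that kind need some structural assumption, however rich the data are.

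We do not know whether similar examples exist with continuous coefficients or with small contrast. Our two media differ in both $\gamma$ and $m$, and the argument does not decide the case in which $m$ is known and only $\gamma$ is sought.

\end{document}
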